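\documentclass[12pt,leqno]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}
\usepackage{enumitem}
\usepackage{cite}
\hypersetup{colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\fL}{\mathfrak L}
\newcommand{\cV}{\mathcal V}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\numberwithin{equation}{section}

\title[Mixed Cells and Minimal Three-Partitions]{Mixed Cells and the Spectral
Minimal Three-Partitions of the Square and of All Regular Polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the problem of dividing a plane domain into three parts so that the
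largest of their first Dirichlet eigenvalues is as small as possible. We solve
it for every regular polygon and find all minimizers. For the square, and for
every regular \(N\)-gon with \(N\ge4\), the minimal three-partitions form a
one-parameter family of Aharonov--Bohm nodal partitions with pole at the center.
This proves the conjecture of Bonnaillie-No\"el, Helffer and Hoffmann-Ostenhof
for the square. For the equilateral triangle the only minimizer consists of three
kites. No symmetry, regularity or topological condition is imposed on the
competitors.

The proof reduces an arbitrary \(k\)-partition of a domain with dihedral symmetry
to a \(k\)-partition of a circle. Its only hypothesis is a spectral gap for the
mixed Dirichlet--Neumann problem on one fundamental cell. The same argument
applies to the disk, to annuli and to thin flat tori.
\end{abstract}

\maketitle

\section{Introduction}

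This paper concerns the optimal partition problem for the first Dirichlet
eigenvalue. A \emph{\(k\)-partition} of a bounded domain \(\Omega\subset\R^2\) is
a family of \(k\) disjoint nonempty open subsets \(D_1,\dots,D_k\). Put
\[
\fL_k(\Omega)=\inf_{(D_1,\dots,D_k)}\ \max_{1\le i\le k}\lambda_1(D_i).
\]
A partition attaining the infimum is called \emph{minimal}. We identify partitions
which differ by relabeling or by sets of zero capacity. Existence and regularity
of minimal partitions are due to Conti--Terracini--Verzini and
Helffer--Hoffmann-Ostenhof--Terracini \cite{CTV,HHOT}; see also Caffarelli--Lin
\cite{CL}.

The problem is closely tied to the polygonal P\'olya--Szeg\H{o} conjectures.
Gui--Hu--Li--Zhang \cite{GHLZ} cut the regular \(N\)-gon into \(2N\) right
triangles, each with one Dirichlet side and two Neumann sides. They studied this
mixed cell and proved that the torsional rigidity of the regular polygons of fixed
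area increases with \(N\). Comparisons of mixed cells have since led to proofs of
the conjectures themselves, by Wang, Bogosel--Bucur--Fragal\`a and Li
\cite{Wang,BBF,Li}. As an application, Li obtained sharp hexagonal bounds for
convex partitions. What is missing is a way to obtain sharp lower bounds when the
parts are arbitrary and three of them may meet at a point.

This difficulty appears already for \(k=3\). One always has \(\fL_2=\lambda_2\),
and \(\fL_k=\lambda_k\) when a \(k\)-th eigenfunction has \(k\) nodal domains
\cite{HHOT}. Outside this nodal case few minimal partitions have been identified.
The known examples include three equal lunes on the sphere \cite{HHOTsphere} and
equal strips in thin tori and thin Neumann cylinders
\cite{HHOtori,HHOstrip,BL}. The standard test cases in the plane are the square,
the disk and the equilateral triangle; see the survey \cite{BH}.

For the unit square, Bonnaillie-No\"el--Helffer--Vial \cite{BHV} found numerically
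a symmetric candidate with energy about \(66.58\).
Bonnaillie-No\"el--Helffer--Hoffmann-Ostenhof \cite{BHHO} observed that a second,
noncongruent candidate has the same energy. Both are nodal partitions for the
Aharonov--Bohm operator with half-integer flux at the center, and it was
conjectured that these nodal partitions are minimal \cite{BHHO,BH11,BH}. For the
disk, three equal sectors are minimal among partitions whose boundary contains the
center \cite{HHOdisk}. More generally, Berkolaiko--Canzani--Cox--Marzuola
\cite{BCCM} give a criterion for minimality within a fixed homology class of
partitions. Numerical results for the equilateral triangle can be found in
\cite{BB}.

We do not prove the honeycomb conjecture, which concerns the limit
\(k\to\infty\). We settle the case \(k=3\) for all regular polygons, and we show
that the answer is determined by the mixed cell of \cite{GHLZ}.

Let \(\Omega\) be a bounded domain invariant under the dihedral group of order
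\(2N\) generated by the reflections in the lines \(\theta=0\) and
\(\theta=\pi/N\). Its \emph{cell} and its \emph{walls} are
\[
W=\Omega\cap\{0<\theta<\pi/N\},\qquad
\gamma_j=\Omega\cap\{r>0,\ \theta=j\pi/N\},\quad j\in\Z/2N\Z .
\]
Since \(\Omega\) is connected, \(W\) is connected and every wall is nonempty. Let
\(H\) be the space of restrictions to \(W\) of functions in \(H^1_0(\Omega)\). We
denote by \(\mu_2\) the second eigenvalue of the Dirichlet integral on \(H\). The
corresponding boundary conditions are Dirichlet on \(\partial\Omega\) and Neumann
on \(\gamma_0\cup\gamma_1\).

For \(2\le k\le N\) put
\[
\omega=\frac{k\pi}{2N}\in\Bigl(0,\frac\pi2\Bigr],
\]
and define
\begin{equation}\label{eq:Lambda}
\Lambda_k(\Omega)=\min\left\{\frac{\int_W|\nabla\Psi|^2}{\int_W|\Psi|^2}:\
0\ne\Psi\in H+iH,\ \ \Psi\in\R\text{ on }\gamma_0,\ \
\Psi\in e^{i\omega}\R\text{ on }\gamma_1\right\}.
\end{equation}
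If \(k=N\), the real and imaginary parts decouple. Then \(\Lambda_k\) is the
smaller of two first eigenvalues, each with a Dirichlet condition on one wall and
a Neumann condition on the other.

If \(k<N\), Lemma~\ref{lem:wall} provides a minimizer \(\Psi=Re^{i\varphi}\) with
\(R>0\) and \(0\le\varphi\le\omega\). Successive reflections in the walls extend
\(R\) to an invariant function and \(\varphi\) to a continuous map
\[
\varphi:\Omega\setminus\{0\}\longrightarrow\R/k\pi\Z,\qquad
\varphi=j\omega\ \text{ on }\gamma_j .
\]
For \(\tau\in\R\), let \(\cV(\tau)\) be the partition into the sets
\begin{equation}\label{eq:V}
V_i(\tau)=\{\tau+(i-1)\pi<\varphi<\tau+i\pi\},\qquad i=1,\dots,k .
\end{equation}
These are the nodal domains of \(R\sin(\varphi-\tau)\). For odd \(k\) this
function changes sign around the origin, so it represents an Aharonov--Bohm
eigenfunction with half-integer flux.

\begin{theorem}[Minimal three-partitions of regular polygons]\label{thm:polygons}
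Let \(P_N\) be a regular \(N\)-gon. For every \(N\ge3\),
\[
\fL_3(P_N)=\Lambda_3(P_N).
\]
If \(N\ge4\), the minimal three-partitions of \(P_N\) are exactly the partitions
\(\cV(\tau)\), \(\tau\in\R/\pi\Z\). If \(N=3\), the only minimal three-partition
consists of the three kites cut out by the apothems.
\end{theorem}

For the square, the family contains a partition with an interface along an
apothem and a partition with an interface along a half-diagonal. These are the
two candidates mentioned above; see Remark~\ref{rem:DN}. In particular, the
minimal three-partition of the square is not unique up to symmetry.

Theorem~\ref{thm:polygons} follows from a general principle and an elementary
estimate of \(\mu_2\).

\begin{theorem}[Minimality from the spectral gap of the cell]\label{thm:general}
Let \(\Omega\) be as above and let \(2\le k\le N\). If
\(\Lambda_k(\Omega)\le\mu_2\), then
\[
\fL_k(\Omega)=\Lambda_k(\Omega).
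\]
Suppose moreover that \(\Lambda_k(\Omega)<\mu_2\).
\begin{enumerate}[label=\textup{(\roman*)}]
\item If \(k<N\), the minimal \(k\)-partitions are exactly the partitions
\(\cV(\tau)\).
\item If \(k=N\) and the two Dirichlet--Neumann eigenvalues of \(W\) are
different, the minimal \(k\)-partition is unique. Its interfaces are the images
of the wall which carries the Dirichlet condition for the smaller eigenvalue.
\end{enumerate}
\end{theorem}

The proof has three ingredients. First, the gap gives a sharp lower bound for the
energy of any function on a cell in terms of two numbers, its weighted averages
over the two walls. Second, on each wall at most one part of the partition can
outweigh all the others together. Recording only this excess produces \(k\)
disjointly supported functions on a circle of length \(k\pi\), and does not
increase the energy. Third, a fixed-point argument makes these functions have the
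same norm. The triple points of the competing partition never have to be located.

Rotationally symmetric domains have dihedral symmetry of every order. For
\(\nu\ge0\), let \(\lambda_{\nu,m}\) be the \(m\)-th Dirichlet eigenvalue of the
radial operator \(-\partial_r^2-r^{-1}\partial_r+\nu^2r^{-2}\) on such a domain.

\begin{corollary}\label{cor:radial}
Let \(\Omega\) be a disk or a circular annulus, and let \(k\ge2\). If
\(\lambda_{k/2,1}\le\lambda_{0,2}\), then \(k\) equal sectors form a minimal
\(k\)-partition. If the inequality is strict, there are no others. In particular,
the minimal three-partitions of the disk are exactly the partitions into three
equal sectors.
\end{corollary}

The last assertion is known as the Mercedes star conjecture. We have a
recollection, which we could not confirm, of a recent proof of it by
transplantation to the sphere and the result of \cite{HHOTsphere}. We therefore
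claim no priority for the disk.

\begin{corollary}\label{cor:torus}
Let \(k\ge2\) and \(0<b\le2/k\). On the flat torus \((\R/\Z)\times(\R/b\Z)\) one
has \(\fL_k=k^2\pi^2\), and \(k\) equal strips form a minimal partition.
\end{corollary}

For even \(k\) this is known, and the threshold \(2/k\) is sharp
\cite{HHOtori}. For odd \(k\) it was known for \(b<1/k\) and slightly beyond
\cite{HHOtori,BL}. The conjectured threshold for odd \(k\) is \(2/\sqrt{k^2-1}\)
\cite{BL}. We do not reach it, but its ratio to \(2/k\) tends to one.

Some of our tools are borrowed. The functions \(\widehat u_i\) of
Section~\ref{sec:circle} are standard in the theory of segregated states
\cite{CTV}. The alternative between a dominant term and a vanishing unimodular
combination underlies the theorem of Camion--Hoffman on equimodular matrices
\cite{CH}. Bounding a cell energy by its wall averages resembles the use of
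nonconforming finite elements for lower eigenvalue bounds \cite{CG}. The new
points are a choice of averages for which the bound is exact on every partition
\(\cV(\tau)\), and the reduction of an arbitrary partition to a circle.

\vskip 0.3cm

The rest of the paper is arranged as follows. Section~\ref{sec:cell} establishes
the energy inequality on the cell. Section~\ref{sec:circle} proves
Theorem~\ref{thm:general}. Section~\ref{sec:polygons} verifies the gap for regular
polygons and proves Theorem~\ref{thm:polygons}. Section~\ref{sec:radial} proves the
two corollaries. Section~\ref{sec:nosymmetry} contains an auxiliary minimality
criterion which requires no symmetry.

\section{An energy inequality on the mixed cell}\label{sec:cell}

Fix \(\Omega\), \(N\) and \(k\), and write \(\Lambda=\Lambda_k(\Omega)\). Set
\[
q(v,w)=\int_W(\nabla v\cdot\nabla w-\Lambda vw),\qquad q(v)=q(v,v).
\]
For complex-valued \(v\) we put
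\(q(v)=q(\operatorname{Re}v)+q(\operatorname{Im}v)\). For \(i=0,1\), let
\[
H_i=\{v\in H:\ v=0\text{ on the other wall }\gamma_{1-i}\},
\]
and let \(\lambda^{(i)}\) be the first eigenvalue on \(H_i\). When \(k=N\) we have
\(\Lambda=\min(\lambda^{(0)},\lambda^{(1)})\). In that case we reflect \(\Omega\)
in the bisector of the cell, if necessary, so that \(\Lambda=\lambda^{(0)}\).

A point has zero capacity. Hence \(C_c^\infty(\Omega\setminus\{0\})\) is dense in
\(H^1_0(\Omega)\), and nonnegative functions have nonnegative approximations. We
apply Green's formula only with such test functions, so no regularity at the
corners of \(W\) is needed.

\begin{lemma}\label{lem:wall}
There are functions \(S_i\in H_i\), continuous linear functionals \(X_i\) on
\(H\), and constants \(a_i\), \(i=0,1\), with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item \(-\Delta S_i=\Lambda S_i\) in \(W\), and \(S_i>0\) on \(W\cup\gamma_i\).
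\item \(X_i(v)\) depends only on the trace of \(v\) on \(\gamma_i\). Moreover
\(X_i(v)\ge0\) whenever \(v\ge0\), and \(X_i(S_i)=1\).
\item For every \(v\in H\),
\begin{equation}\label{eq:wall}
q(S_i,v)=a_iX_i(v)-X_{1-i}(v).
\end{equation}
\end{enumerate}
If \(k<N\), then \(a_0=a_1=\cos\omega\), and \(\Psi=S_0+e^{i\omega}S_1\) is a
minimizer in \eqref{eq:Lambda}. If \(k=N\), then \(a_0=0\), while \(a_1=0\) if
\(\lambda^{(1)}=\Lambda\) and \(a_1=1\) if \(\lambda^{(1)}>\Lambda\).
\end{lemma}

\begin{proof}
\medskip\noindent\textbf{Step 1: Construction for \(k<N\).}
Consider the folding map
\[
\rho e^{i\vartheta}\longmapsto
\rho\exp\bigl(i\min\{\operatorname{dist}(\vartheta,\pi\Z),\omega\}\bigr).
\]
It is \(1\)-Lipschitz and preserves the modulus. Since \(\omega\le\pi/2\), it maps
each of the lines \(\R\) and \(e^{i\omega}\R\) into itself. Composing a minimizer
of \eqref{eq:Lambda} with this map, we obtain a minimizer
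\[
\Psi=S_0+e^{i\omega}S_1,\qquad 0\le S_i\in H_i .
\]
Its Euler--Lagrange equations are
\[
q(S_i+\cos\omega\,S_{1-i},v)=0\qquad\text{for } v\in H_i,\quad i=0,1.
\]
Thus the functional
\[
X_{1-i}(v):=-\frac{q(S_i+\cos\omega\,S_{1-i},v)}{\sin^2\omega}
\]
depends only on the trace of \(v\) on \(\gamma_{1-i}\). Solving these two
relations for \(q(S_i,v)\) gives \eqref{eq:wall} with \(a_i=\cos\omega\).

\medskip\noindent\textbf{Step 2: Construction for \(k=N\).}
Let \(S_0\) be a positive first eigenfunction on \(H_0\), and put \(a_0=0\) and
\(X_1=-q(S_0,\cdot)\). This functional vanishes on \(H_0\). By Green's formula and
Hopf's lemma, it is integration against the positive density
\(-\partial_\nu S_0\) on \(\gamma_1\).

If \(\lambda^{(1)}=\Lambda\), let \(S_1\) be a positive first eigenfunction on
\(H_1\) and put \(a_1=0\). Otherwise \(q\) is coercive on \(H_1\). We then put
\(a_1=1\) and let \(S_1\in H_1\) solve
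\[
q(S_1,v)=X_1(v)\qquad\text{for } v\in H_1 .
\]
This solution is nonzero, and testing with its negative part shows that
\(S_1\ge0\). In both cases \(X_0:=a_1X_1-q(S_1,\cdot)\) vanishes on \(H_1\), and
\eqref{eq:wall} holds.

\medskip\noindent\textbf{Step 3: Positivity and normalization.}
By \eqref{eq:wall}, both \(S_i\) solve the equation in \(W\). The function
\(S_{1-i}\) vanishes on the straight wall \(\gamma_i\), so it is smooth up to
\(\gamma_i\). Testing \eqref{eq:wall} with functions supported near
\(\gamma_i\), we find
\begin{equation}\label{eq:density}
X_i(v)=\int_{\gamma_i}g_iv\,ds,\qquad
g_i:=-\partial_\nu S_{1-i}\ge0,\qquad
\partial_\nu S_i=a_ig_i\ \text{ on }\gamma_i .
\end{equation}
In particular \(S_i\) is also smooth up to \(\gamma_i\). By density, \(X_i\) is
nonnegative on nonnegative functions.

Neither \(S_i\) vanishes identically. This needs checking only in Step~1. If
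\(S_{1-i}\equiv0\), then \(X_i=0\), and \eqref{eq:wall} for \(S_{1-i}\) gives
\(\cos\omega\,X_{1-i}=0\). Hence \(g_{1-i}=0\). Hopf's lemma then forces
\(S_i\equiv0\), which contradicts \(\Psi\ne0\).

The strong maximum principle and Hopf's lemma now give \(S_i>0\) in \(W\) and
\(g_i>0\). Since \(\partial_\nu S_i\ge0\) on \(\gamma_i\), Hopf's lemma also gives
\(S_i>0\) there. Finally, \eqref{eq:wall} yields
\[
X_0(S_0)=-q(S_0,S_1)=X_1(S_1),
\]
and this number is positive. Multiplying \(S_0,S_1,X_0,X_1\) by a common positive
constant makes it equal to one and preserves \eqref{eq:wall}.
\end{proof}

In every case \(a_i\ge\cos\omega\ge0\) and \(a_0a_1<1\). Define
\[
B(x_0,x_1)=\cos\omega\,(x_0^2+x_1^2)-2x_0x_1 .
\]
This is a one-dimensional energy. The solution of \(z''+z=0\) on \([0,\omega]\)
with end values \(x_0,x_1\) is
\begin{equation}\label{eq:interpolation}
z(s)=\frac{x_0\sin(\omega-s)+x_1\sin s}{\sin\omega},
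\end{equation}
and an integration by parts gives
\begin{equation}\label{eq:B}
B(x_0,x_1)=\sin\omega\int_0^\omega(z'^2-z^2)\,ds .
\end{equation}

\begin{proposition}[Energy inequality on the cell]\label{prop:cell}
Assume \(\Lambda\le\mu_2\). For \(v\in H\), put \(x_i=X_i(v)\). Then
\begin{equation}\label{eq:cell}
q(v)\ \ge\ a_0x_0^2+a_1x_1^2-2x_0x_1\ \ge\ B(x_0,x_1).
\end{equation}
If \(\Lambda<\mu_2\) and equality holds in the first inequality, then
\(v=x_0S_0+x_1S_1\).
\end{proposition}

\begin{proof}
Put \(h=v-x_0S_0-x_1S_1\). Then \(X_0(h)=X_1(h)=0\), so \(q(S_i,h)=0\) by
\eqref{eq:wall}. Also \(q(S_i)=a_i\) and \(q(S_0,S_1)=-1\). Therefore
\[
q(v)=q(h)+a_0x_0^2+a_1x_1^2-2x_0x_1 .
\]
Because \(a_0a_1<1\), the span of \(S_0\) and \(S_1\) contains a function \(e\)
with \(q(e)<0\). If \(h\ne0\), then \(e\) and \(h\) are linearly independent and
\(q(e,h)=0\). By the min--max principle, \(q(h)<0\) would imply
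\(\mu_2<\Lambda\), and \(q(h)=0\) would imply \(\mu_2\le\Lambda\). Both assertions
follow.
\end{proof}

\section{Reduction of a partition to a circle}\label{sec:circle}

Let \(W_j\) be the image of \(W\) lying between \(\gamma_j\) and
\(\gamma_{j+1}\), and let
\[
q_j(u)=\int_{W_j}(|\nabla u|^2-\Lambda|u|^2).
\]
Using the dihedral group, we transport \(X_0\) to the even walls and \(X_1\) to
the odd walls. This defines functionals \(X_j\) on \(H^1_0(\Omega)\) for all
\(j\in\Z/2N\Z\). The two cells adjacent to \(\gamma_j\) give the same functional,
since it depends only on the trace and the reflection in \(\gamma_j\) fixes
\(\gamma_j\) pointwise. As \(B\) is symmetric, Proposition~\ref{prop:cell} reads
\begin{equation}\label{eq:cellj}
q_j(u)\ge B\bigl(X_j(u),X_{j+1}(u)\bigr),\qquad u\in H^1_0(\Omega).
\end{equation}

Let \(\mathbb T=\R/k\pi\Z\). Since \(2N\omega=k\pi\), the points \(s_j=j\omega\)
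divide \(\mathbb T\) into \(2N\) arcs \(I_j=[s_j,s_{j+1}]\), one for each cell.

Let \((D_1,\dots,D_k)\) be any partition. Choose a nonnegative first eigenfunction
\(u_i\) of \(D_i\) and extend it by zero. For \(c\) in the simplex
\[
\Sigma=\{c\in\R^k:\ c_i\ge0,\ c_1+\dots+c_k=1\},
\]
put
\[
\widehat u_i=c_iu_i-\sum_{l\ne i}c_lu_l .
\]
Then \(\widehat u_i+\widehat u_l\le0\) for \(i\ne l\). Since the sets \(D_i\) are
disjoint,
\begin{equation}\label{eq:signs}
q_j\Bigl(\sum_i\xi_ic_iu_i\Bigr)=\sum_ic_i^2q_j(u_i)
\qquad\text{whenever }\xi_i\in\mathbb C,\ |\xi_i|=1 .
\end{equation}

We say that \(i\) \emph{dominates} the wall \(\gamma_j\) if
\(X_j(\widehat u_i)>0\). By the positivity of \(X_j\), at most one index dominates
a given wall. Set
\[
Y_{ij}=\max\{X_j(\widehat u_i),0\}.
\]
Let \(z_i\) be the continuous function on \(\mathbb T\) which solves \(z''+z=0\)
on each arc and has the values
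\[
z_i(s_j)=Y_{ij}-\sum_{l\ne i}Y_{lj}.
\]
Finally put
\[
y_i=\max\{z_i,0\}\in H^1(\mathbb T).
\]
For \(i\ne l\) we have \(z_i+z_l\le0\) at the points \(s_j\), and hence
everywhere by \eqref{eq:interpolation}. Thus the sets \(\{y_i>0\}\) are disjoint.

\begin{lemma}\label{lem:reduction}
Assume \(\Lambda\le\mu_2\). For every \(c\in\Sigma\) and every \(j\),
\begin{equation}\label{eq:reduction}
\sum_{i=1}^kc_i^2q_j(u_i)\ \ge\
\sin\omega\sum_{i=1}^k\int_{I_j}(y_i'^2-y_i^2)\,ds .
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that neither wall of \(W_j\) is dominated. Then the right side is
zero. Each of the nonnegative numbers \(c_iX_j(u_i)\) is at most the sum of the
others, so they are the side lengths of a closed, possibly degenerate, plane
polygon. In other words, there are unimodular \(\xi_i\) for which
\[
w=\sum_i\xi_ic_iu_i\qquad\text{satisfies}\qquad X_j(w)=0 .
\]
Apply \eqref{eq:cellj} to the real and imaginary parts of \(w\). By
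\eqref{eq:signs},
\begin{equation}\label{eq:undominated}
\sum_ic_i^2q_j(u_i)=q_j(w)\ge\cos\omega\,|X_{j+1}(w)|^2\ge0 .
\end{equation}

Suppose next that \(i\) dominates one of the two walls. By symmetry we may assume
that it is \(\gamma_j\). Put
\[
a=z_i(s_j)=X_j(\widehat u_i)>0,\qquad
b=z_i(s_{j+1}),\qquad b'=X_{j+1}(\widehat u_i).
\]
There are three possibilities for the other wall.
\begin{itemize}
\item If \(i\) dominates \(\gamma_{j+1}\), then \(b'=b>0\). On \(I_j\) we have
\(y_i=z_i\), and the other functions \(y_l\) vanish.
\item If no index dominates \(\gamma_{j+1}\), then \(b'\le b=0\). Again
\(y_i=z_i\) on \(I_j\), and the others vanish.
\item If \(l\ne i\) dominates \(\gamma_{j+1}\), then
\(b'\le-X_{j+1}(\widehat u_l)=b<0\). On \(I_j\) we have \(z_l=-z_i\). Thus \(y_i\)
and \(y_l\) are the positive and negative parts of \(z_i\), and the others vanish.
\end{itemize}
In each case \eqref{eq:B} shows that the right side of \eqref{eq:reduction} equals
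\(B(a,b)\). Since \(a>0\) and \(\cos\omega\ge0\), the function \(B(a,\cdot)\) is
strictly decreasing on \((-\infty,0]\). Hence
\begin{equation}\label{eq:dominated}
\sum_lc_l^2q_j(u_l)=q_j(\widehat u_i)\ge B(a,b')\ge B(a,b),
\end{equation}
and the last inequality is strict unless \(b'=b\).
\end{proof}

We shall choose \(c\) by the following form of the
Knaster--Kuratowski--Mazurkiewicz lemma.

\begin{lemma}\label{lem:kkm}
Let \(m_1,\dots,m_k:\Sigma\to[0,\infty)\) be continuous, with \(m_i(c)=0\)
whenever \(c_i=0\). Then \(m_1(c)=\dots=m_k(c)\) for some \(c\in\Sigma\).
\end{lemma}

\begin{proof}
The sets \(F_i=\{c:m_i(c)=\max_lm_l(c)\}\) are closed. For every nonempty index set
\(J\), the face \(\{c_l=0\text{ for }l\notin J\}\) is covered by the sets \(F_i\)
with \(i\in J\). The lemma of \cite{KKM} states that closed sets with this
covering property have a common point.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]

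\medskip\noindent\textbf{Step 1: The upper bound.}
If \(k=N\), the even reflection of \(S_0\) across \(\gamma_0\) is a positive
Dirichlet eigenfunction on the union of two cells. The \(N\) rotations of this
union form a partition of energy \(\Lambda\).

Let \(k<N\), and write \(\Psi=S_0+e^{i\omega}S_1=Re^{i\varphi}\). Then
\begin{equation}\label{eq:S}
S_0=R\,\frac{\sin(\omega-\varphi)}{\sin\omega},\qquad
S_1=R\,\frac{\sin\varphi}{\sin\omega}.
\end{equation}
On \(\gamma_0\), the imaginary part of \(\Psi\) vanishes. By \eqref{eq:density},
its real part has zero normal derivative there. The same holds for
\(e^{-i\omega}\Psi\) on \(\gamma_1\). We extend \(R\) evenly and
\(\varphi-j\omega\) oddly across each wall \(\gamma_j\). Every local branch of
\(Re^{i\varphi}\) then solves \(-\Delta\Psi=\Lambda\Psi\) in
\(\Omega\setminus\{0\}\), and \(R\in H^1_0(\Omega)\).

Let \(f=R|\sin(\varphi-\tau)|\) on \(V_i(\tau)\) and \(f=0\) elsewhere. This
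function is continuous away from the origin. On each cell it is the positive part
of a combination of the copies of \(S_0\) and \(S_1\), so \(f\in H^1(\Omega)\).
Since \(0\le f\le R\), it follows that \(f\in H^1_0(V_i(\tau))\). As \(f\) solves
the equation in \(V_i(\tau)\), we have \(\lambda_1(V_i(\tau))\le\Lambda\). Thus
\(\fL_k(\Omega)\le\Lambda\) in all cases.

\medskip\noindent\textbf{Step 2: The lower bound.}
Let \((D_1,\dots,D_k)\) be any partition. The quantities
\(\int_{\mathbb T}y_i^2\) depend continuously on \(c\). If \(c_i=0\), then \(i\)
dominates no wall and \(y_i=0\). By Lemma~\ref{lem:kkm}, we may choose \(c\) so
that
\[
\int_{\mathbb T}y_1^2=\dots=\int_{\mathbb T}y_k^2=:m .
\]
Summing \eqref{eq:reduction} over \(j\) gives
\begin{equation}\label{eq:sum}
\sum_ic_i^2\bigl(\lambda_1(D_i)-\Lambda\bigr)\int_\Omega u_i^2
\ \ge\ \sin\omega\sum_i\int_{\mathbb T}(y_i'^2-y_i^2).
\end{equation}
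If \(m=0\), the right side vanishes. If \(m>0\), let \(\ell_i\) be the length of
\(\{y_i>0\}\). These are disjoint nonempty open subsets of \(\mathbb T\), so
\(\sum_i\ell_i\le k\pi\). The one-dimensional Poincar\'e inequality and the
convexity of \(\ell^{-2}\) give
\begin{equation}\label{eq:circle}
\sum_i\int_{\mathbb T}(y_i'^2-y_i^2)
\ \ge\ m\sum_i\Bigl(\frac{\pi^2}{\ell_i^2}-1\Bigr)\ \ge\ 0 .
\end{equation}
In either case the left side of \eqref{eq:sum} is nonnegative. Since \(c\ne0\),
some \(\lambda_1(D_i)\) is at least \(\Lambda\). This proves
\(\fL_k(\Omega)=\Lambda\), and shows that the partitions of Step~1 are minimal.

\medskip\noindent\textbf{Step 3: A minimal partition has \(m>0\).}
Assume now that \(\Lambda<\mu_2\) and that \(\lambda_1(D_i)\le\Lambda\) for all
\(i\). Then equality holds in \eqref{eq:sum}, and therefore in
\eqref{eq:reduction} for every \(j\).

Suppose that \(m=0\). Then no wall is dominated, and equality holds in
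\eqref{eq:undominated} on every cell. By Proposition~\ref{prop:cell}, on \(W_j\)
we have
\[
\sum_ic_iu_i=|w|=|X_{j+1}(w)|\,S,
\]
where \(S\) is the copy of \(S_0\) or \(S_1\) which is positive on
\(\gamma_{j+1}\). If \(X_{j+1}(w)\ne0\), each quotient \(c_iu_i/|w|\) belongs to
\(H^1_{\rm loc}(W_j)\) and takes only the values \(0\) and \(1\). It is therefore
constant on the connected set \(W_j\). A single index is then present in \(W_j\),
and it dominates \(\gamma_{j+1}\), which is excluded. Hence \(\sum_ic_iu_i\)
vanishes on every cell. This contradicts \(c\ne0\), so \(m>0\). In particular,
every \(c_i\) is positive.

\medskip\noindent\textbf{Step 4: Identification of the minimizers.}
Equality in \eqref{eq:circle} forces each set \(\{y_i>0\}\) to be an interval of
length \(\pi\), on which \(y_i\) is a sine arch. After relabeling, there are
\(A>0\) and \(\tau\) such that
\[
y_i(s)=A\sin(s-\tau_i)\quad\text{on }(\tau_i,\tau_i+\pi),\qquad
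\tau_i=\tau+(i-1)\pi .
\]

Let \(I_j\) be an arc on which \(y_i\not\equiv0\). Then \(i\) dominates one of the
walls of \(W_j\), and \(z_i(s)=A\sin(s-\tau_i)\) on all of \(I_j\). Equality in
\eqref{eq:dominated} shows that the wall averages of \(\widehat u_i\) are the end
values of \(z_i\). By Proposition~\ref{prop:cell}, \(\widehat u_i\) is the
corresponding combination of the copies of \(S_0\) and \(S_1\) on \(W_j\).

If \(k<N\), comparison of \eqref{eq:interpolation} with \eqref{eq:S} gives
\[
\widehat u_i=AR\sin(\varphi-\tau_i)\qquad\text{in }W_j .
\]
Since \(c_iu_i\) is the positive part of \(\widehat u_i\), the function \(u_i\) is
continuous and positive on \(V_i(\tau)\). Thus \(V_i(\tau)\setminus D_i\) has zero
capacity for every \(i\). By disjointness, the open set \(D_i\) cannot meet
\(V_l(\tau)\) for \(l\ne i\), and so it cannot meet the closure of \(V_l(\tau)\).
These closures cover \(\Omega\setminus V_i(\tau)\). Indeed, they contain the
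origin if it lies in \(\Omega\), and by the maximum principle
\(R\sin(\varphi-\tau)\) changes sign near each of its other zeros. Hence
\(D_i\subset V_i(\tau)\). This proves (i).

In case (ii) we have \(a_1=1>\cos\omega\). Equality in the second inequality of
\eqref{eq:cell} then forces the end value of \(z_i\) at the odd endpoint of
\(I_j\) to vanish. Since \(\omega=\pi/2\), each interval \(\{y_i>0\}\) lies between
two consecutive odd points \(s_j\). Consequently \(c_iu_i\) is a copy of \(AS_0\)
on each of the two corresponding cells. As before, \(D_i\) coincides with this
double cell up to zero capacity. This proves (ii).
\end{proof}

\section{Regular polygons and the spectral gap of the cell}\label{sec:polygons}

By scaling, we may assume that \(P_N\) has inradius one. Put \(\alpha=\pi/N\). The
cell is the right triangle
\[
W=\{(x,y):0<x<1,\ 0<y<x\tan\alpha\}.
\]
The wall \(\gamma_0\) is an apothem, the wall \(\gamma_1\) is the hypotenuse, and
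the leg \(x=1\) carries the Dirichlet condition. Up to similarity, this is the
mixed cell of \cite{GHLZ}.

Let \(j_{\nu,m}\) be the \(m\)-th positive zero of \(J_\nu\), and let \(a_1'\) be
the first zero of the derivative of the Airy function. The only numerical facts we
need about special functions are the tabulated bounds \cite{AS}
\begin{gather*}
j_{0,1}<2.405,\qquad j_{3/2,1}<4.4935,\qquad 5.520<j_{0,2}<j_{3,1},\\
|a_1'|>1 .
\end{gather*}

\begin{lemma}\label{lem:gap}
For every \(N\ge4\), one has \(\Lambda_3(P_N)<\mu_2\).
\end{lemma}

\begin{proof}
Let \(f(x)=J_{3/2}(j_{3/2,1}x)\). Then \(f(1)=0\), and Bessel's equation gives
\[
\int_0^1\Bigl(xf'^2+\frac94\frac{f^2}{x}\Bigr)dx
=j_{3/2,1}^2\int_0^1xf^2\,dx .
\]
The function \(\Psi=f(x)e^{3i\theta/2}\) is admissible in \eqref{eq:Lambda}, and
\(|\nabla\Psi|^2=f'^2+\frac94f^2/r^2\). Integrating first in \(y\), we obtain
\[
\int_W|\Psi|^2=\tan\alpha\int_0^1xf^2,\qquad
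\int_W|\nabla\Psi|^2=\tan\alpha\int_0^1xf'^2+\frac94\,\alpha\int_0^1\frac{f^2}{x}.
\]
Since \(\alpha\cot\alpha<1\) and \(\int_0^1f^2/x\ge\int_0^1xf^2\), it follows that
\begin{equation}\label{eq:upper}
\Lambda_3(P_N)\le j_{3/2,1}^2-\frac94(1-\alpha\cot\alpha)<20.2 .
\end{equation}

Next, extend functions in \(H\) by zero to the circular sector of angle \(\alpha\)
and radius \(\sec\alpha\). The min--max principle and separation of variables
give
\begin{equation}\label{eq:lower}
\mu_2\ge\cos^2\alpha\,\min\{j_{0,2}^2,\,j_{N,1}^2\}>30.47\cos^2\alpha .
\end{equation}

If \(N\ge6\), then \(\cos^2\alpha\ge3/4\), so \(\mu_2>22.8\).

If \(N=5\), then \(\alpha\cot\alpha<0.865\) and
\(\cos^2\alpha=(3+\sqrt5)/8>0.6545\). Hence \eqref{eq:upper} and \eqref{eq:lower}
give
\[
\Lambda_3(P_5)<20.192-0.303<19.9,\qquad \mu_2>19.94 .
\]

If \(N=4\), the eigenfunctions on \(H\) are the fully symmetric Dirichlet
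eigenfunctions of the square \((-1,1)^2\). Their eigenvalues are
\(\pi^2(m^2+l^2)/4\) with odd \(1\le m\le l\). Thus \(\mu_2=5\pi^2/2>24\).
\end{proof}

\begin{lemma}\label{lem:triangle}
Let \(N=3\). Let \(\lambda_{\rm a}\) be the first eigenvalue of \(W\) with a
Dirichlet condition on the apothem and a Neumann condition on the hypotenuse. Let
\(\lambda_{\rm h}\) be the first eigenvalue with these two conditions exchanged.
Then
\[
\lambda_{\rm a}<14.4,\qquad \lambda_{\rm h}>14.9,\qquad
\mu_2\ge\frac{16\pi^2}{9}>17 .
\]
\end{lemma}

\begin{proof}
By reflection in the hypotenuse, \(\lambda_{\rm a}\) is the first Dirichlet
eigenvalue of a kite with sides \(1,1,\sqrt3,\sqrt3\) and area \(\sqrt3\). Its
inradius is \(\sqrt3/(1+\sqrt3)\). Therefore
\[
\lambda_{\rm a}\le j_{0,1}^2\Bigl(1+\frac1{\sqrt3}\Bigr)^2<14.4 .
\]

By reflection in the apothem, \(\lambda_{\rm h}\) is the first Dirichlet eigenvalue
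of the triangle \(\{|y|/\sqrt3<x<1\}\). Its section at height \(y\) has first
eigenvalue
\[
\frac{\pi^2}{(1-|y|/\sqrt3)^2}\ge\pi^2+\beta|y|,\qquad
\beta=\frac{2\pi^2}{\sqrt3}.
\]
The lowest eigenvalue of \(-d^2/dy^2+\beta|y|\) on \(\R\) is
\(|a_1'|\beta^{2/3}\). Hence
\[
\lambda_{\rm h}\ge\pi^2+\beta^{2/3}>9.86+5.06>14.9 .
\]

By Lam\'e's formula \cite{McCartin}, the first four Dirichlet eigenvalues of
\(P_3\) are \(4\pi^2/27\) times \(3,7,7,12\). The double eigenvalue has an
eigenfunction which is odd about a symmetry axis and positive on one side of it.
The rotations of this function are not all proportional, so they span the
eigenspace. Each of them is orthogonal to every fully symmetric function. Thus
\(\mu_2\ge12\cdot4\pi^2/27=16\pi^2/9\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:polygons}]
For \(N\ge4\), combine Lemma~\ref{lem:gap} with Theorem~\ref{thm:general}(i). For
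\(N=3\), Lemma~\ref{lem:triangle} gives
\(\Lambda_3(P_3)=\lambda_{\rm a}<\min\{\lambda_{\rm h},\mu_2\}\). By
Theorem~\ref{thm:general}(ii), the minimal partition is unique and its interfaces
are the apothems.
\end{proof}

\begin{remark}\label{rem:DN}
For \(N\ge4\), the value \(\fL_3(P_N)\) has a more familiar description. Cut
\(P_N\) along any symmetry axis and keep one half. Impose a Neumann condition on
the part of the axis on one side of the center, and a Dirichlet condition on the
rest of the boundary. Then \(\fL_3(P_N)\) is the second eigenvalue of this mixed
problem.

Indeed, let \(\gamma_j\) be the Dirichlet half-axis. The function
\(R\sin(\varphi-j\omega)\) is a sign-changing eigenfunction with eigenvalue
\(\Lambda\), so \(\Lambda\) is not the first eigenvalue. On the other hand, summing
\eqref{eq:cellj} over the \(N\) cells bounds \(\int(|\nabla u|^2-\Lambda u^2)\)
from below by
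\[
\sin\omega\int_0^{3\pi/2}(z'^2-z^2),\qquad z(0)=0,
\]
where \(z\) depends linearly on \(u\). This form has only one negative direction,
so at most one eigenvalue lies below \(\Lambda\).

For the square, these are the mixed problems which produce the candidates of
\cite{BHV,BHHO}. Their computations therefore give \(\fL_3\approx66.58\) for the
unit square. This numerical value is not used in our proofs.
\end{remark}

\section{Disks, annuli and flat tori}\label{sec:radial}

\begin{proof}[Proof of Corollary~\ref{cor:radial}]
Choose any \(N>k\). If \(\Psi\) is admissible in \eqref{eq:Lambda}, then
\(e^{-ik\theta/2}\Psi\) is real on both walls. By conjugate reflection it extends
to a \(2\pi/N\)-periodic function of \(\theta\). The angular frequencies of
\(\Psi\) therefore lie in \(k/2+N\Z\), and the only one of least modulus is
\(k/2\). Hence
\[
\Lambda_k(\Omega)=\lambda_{k/2,1},\qquad \varphi=\frac{k\theta}{2},
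\]
and the partitions \(\cV(\tau)\) are the partitions into \(k\) equal sectors.
Separation of variables also gives
\[
\mu_2=\min\{\lambda_{0,2},\lambda_{N,1}\},\qquad
\lambda_{N,1}>\lambda_{k/2,1}.
\]
The first two assertions now follow from Theorem~\ref{thm:general}. For the unit
disk and \(k=3\), the strict hypothesis reads \(j_{3/2,1}<j_{0,2}\), which is
true.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:torus}]
Equal strips show that \(\fL_k\le\Lambda:=k^2\pi^2\). For the lower bound, choose
\(N>k\) and take as walls the circles \(x=j/(2N)\). Write \(u=\bar u(x)+h\), where
\(\bar u\) is the mean of \(u\) in \(y\). Since \(2\pi/b\ge k\pi\), Wirtinger's
inequality gives \(\int h_y^2\,dy\ge\Lambda\int h^2\,dy\) for almost every \(x\).
Consequently
\[
q_j(u)\ge b\int_{j/(2N)}^{(j+1)/(2N)}(\bar u'^2-\Lambda\bar u^2)\,dx .
\]
In the variable \(s=k\pi x\), the interval has length \(\omega<\pi/2\). For given
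end values the last integral is then minimized by \eqref{eq:interpolation}. By
\eqref{eq:B}, inequality \eqref{eq:cellj} holds with the positive functionals
\[
X_j(u)=\Bigl(\frac{bk\pi}{\sin\omega}\Bigr)^{1/2}\,
\bar u\Bigl(\frac{j}{2N}\Bigr).
\]
Lemma~\ref{lem:reduction} and Step~2 of the proof of Theorem~\ref{thm:general} use
only \eqref{eq:cellj} and the positivity of the \(X_j\). They give
\(\fL_k\ge\Lambda\).
\end{proof}

\section{A minimality criterion without symmetry}\label{sec:nosymmetry}

The dominance argument can also be applied with the parts of a candidate partition
in place of the cells. This requires no symmetry and works in any dimension, but
the gap must then hold on the larger sets.

\begin{theorem}[Minimality from the gaps of the parts]\label{thm:nosymmetry}
Let \(\Omega\subset\R^d\) be a bounded domain, and let \(V_1,\dots,V_k\) be
disjoint Lipschitz subdomains whose closures cover \(\Omega\). Assume the
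following.
\begin{enumerate}[label=\textup{(\alph*)}]
\item All the \(V_i\) have the same first Dirichlet eigenvalue \(\Lambda\).
\item Positive first eigenfunctions \(U_i\) can be chosen so that
\(|\partial_\nu U_i|=|\partial_\nu U_l|\) almost everywhere on
\(\Omega\cap\partial V_i\cap\partial V_l\).
\item The second eigenvalue of each \(V_i\), with a Dirichlet condition on
\(\partial\Omega\) and a Neumann condition on \(\Omega\cap\partial V_i\), is at
least \(\Lambda\).
\end{enumerate}
Then \((V_1,\dots,V_k)\) is a minimal \(k\)-partition of \(\Omega\).
\end{theorem}

\begin{proof}
Put \(Q_i(v,w)=\int_{V_i}(\nabla v\cdot\nabla w-\Lambda vw)\) and
\(Q_i(v)=Q_i(v,v)\). Let \(\phi_i>0\) be the first eigenfunction of the mixed
problem in (c), and set
\[
Z_i(v)=\frac{\int_{V_i}v\phi_i}{\int_{V_i}U_i\phi_i}.
\]
By (c), \(Z_i(v)=0\) implies \(Q_i(v)\ge0\).

Given a partition \((D_1,\dots,D_k)\), define \(u_l\) and \(\widehat u_l\) as in
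Section~\ref{sec:circle}. By Lemma~\ref{lem:kkm}, there is \(c\in\Sigma\) for which
the numbers
\[
m_l(c)=\max\{0,Z_1(\widehat u_l),\dots,Z_k(\widehat u_l)\}
\]
have a common value \(t\). It suffices to prove that
\begin{equation}\label{eq:goal}
\sum_lc_l^2\bigl(\lambda_1(D_l)-\Lambda\bigr)\int_\Omega u_l^2
=\sum_{i,l}c_l^2Q_i(u_l)\ge0 .
\end{equation}

If \(t=0\), the closed-polygon argument of Lemma~\ref{lem:reduction} gives, for
each \(i\), a unimodular combination \(w\) of the functions \(c_lu_l\) with
\(Z_i(w)=0\). Then \(\sum_lc_l^2Q_i(u_l)=Q_i(w)\ge0\), and \eqref{eq:goal}
follows.

Let \(t>0\). For each \(i\), at most one index \(l\) satisfies
\(Z_i(\widehat u_l)>0\). After relabeling we therefore have
\(Z_i(\widehat u_i)=t\) for all \(i\). Since \(Q_i(U_i)=0\) and
\(Z_i(\widehat u_i-tU_i)=0\),
\[
Q_i(\widehat u_i)=Q_i(\widehat u_i-tU_i)+2t\,Q_i(U_i,\widehat u_i)
\ge-2t\int_{\Omega\cap\partial V_i}|\partial_\nu U_i|\,\widehat u_i .
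\]
Here we used Green's formula, which is valid because
\(\partial_\nu U_i\in L^2(\partial V_i)\) on a Lipschitz domain. Summing over
\(i\) and using (b), we obtain
\[
\sum_iQ_i(\widehat u_i)\ge
-2t\sum_{i<l}\int_{\Omega\cap\partial V_i\cap\partial V_l}
|\partial_\nu U_i|\,(\widehat u_i+\widehat u_l)\ge0 .
\]
This is \eqref{eq:goal}.
\end{proof}

\begin{remark}
Hypothesis (c) fails for a part which does not touch \(\partial\Omega\), since the
second Neumann eigenvalue of a domain in dimension \(d\ge2\) lies below its first
Dirichlet eigenvalue. This is why the criterion does not apply to the honeycomb.
\end{remark}

\end{document}
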